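\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{conj}{Conjecture}

\newcommand{\si}{\Sigma}
\newcommand{\hy}{\mathbb{H}^{3}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rea}{\operatorname{Re}}
\newcommand{\nil}{\operatorname{Nil_3}}
\newcommand{\psl}{\widetilde{\operatorname{SL}}_2}

\title{A hyperbolic counterexample to a conjecture of Meeks, P\'erez and Ros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Weeks manifold, with its metric of constant curvature $-1$, contains no closed embedded stable minimal surface. Hence the conjecture of Meeks, P\'erez and Ros fails for a hyperbolic metric, which answers a question of Lima.
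\end{abstract}

\maketitle

\section{Introduction}

A closed two-sided minimal surface in a Riemannian $3$-manifold is stable when no variation decreases its area to second order. Minimizing area in the class of an incompressible surface produces such a surface, whereas positive Ricci curvature excludes them. Meeks, P\'erez and Ros \cite{MPR} proposed the following.

\begin{conj}[Meeks, P\'erez, Ros]
A closed Riemannian $3$-manifold which is not finitely covered by the $3$-sphere contains a closed embedded minimal surface whose two-sided covering is stable.
\end{conj}

Lima \cite{L} found counterexamples among the quotients of $\nil$ and $\psl(\re)$, and proved that the statement holds for immersed surfaces. His examples rely on the Killing field tangent to a Seifert fibration. He asked whether the conjecture holds for every metric on a closed non-Haken hyperbolic manifold, and stressed that this was unknown even for the hyperbolic metric. We show that the answer is negative in that case.

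\begin{thm}\label{weeks}
The Weeks manifold, endowed with its hyperbolic metric, does not contain any closed embedded minimal surface whose two-sided covering is stable.
\end{thm}

The Weeks manifold has volume $0.94270\ldots$ and first homology $\z/5\oplus\z/5$. In particular, each connected closed embedded surface in it is two-sided and separating. Theorem \ref{weeks} is a consequence of the following estimate, whose hypotheses we verify for this manifold in Section \ref{example}.

\begin{thm}\label{volume}
Let $M=\hy/\Gamma$ be a closed hyperbolic $3$-manifold with $H_1(M;\z/2)=0$. Suppose that every nontrivial $\gamma\in\Gamma$ has translation length $\ell(\gamma)\geq 0.584$, and that
\begin{equation}\label{hyp}
|\im\tr\gamma|\geq 0.5622\quad\text{or}\quad \ell(\gamma)\geq 2.33 .
\end{equation}
If $\si\subset M$ is a connected, closed, embedded, stable minimal surface, then both components of $M\setminus\si$ have volume greater than $0.4714$.
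\end{thm}

The closest earlier estimate is due to Agol, Storm and Thurston \cite{AST}, who bound the volume of a hyperbolic manifold with minimal boundary from below by means of the simplicial volume of its double. That bound vanishes for a handlebody, so it does not settle the question above.

We work instead with the cut locus of $\si$ inside one of its sides. A divergence identity bounds the volume of this side from below in terms of the level curves of the distance function on the cut locus. Some of these curves must be homotopically nontrivial, and \eqref{hyp} forces the normal of $\si$ to turn along them unless they are long. The curvature estimate we need is an explicit form of Schoen's \cite{Sc}, obtained by the method of Pogorelov \cite{Po}. The use of a differential inequality for the radius of inscribed balls is in the spirit of Andrews \cite{An} and Brendle \cite{Br}.

Section \ref{prelim} contains the tools, and Theorem \ref{volume} is proved in Section \ref{main}. The constants matter, and we reduce every numerical step to explicit inequalities in one variable. Section \ref{last} gives two consequences and a question.

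\section{Stable surfaces in hyperbolic $3$-manifolds}\label{prelim}

Let $\si$ be a connected, closed, two-sided, stable minimal surface in an orientable hyperbolic $3$-manifold $M$. Denote by $A$ its shape operator and by $\pm\lambda$, $\lambda\geq0$, its principal curvatures. The Gauss curvature is $-1-\lambda^2$, and stability means that
\begin{equation}\label{stab}
2\int_\si(\lambda^2-1)\phi^2\leq\int_\si|\nabla\phi|^2\quad\text{for all }\phi .
\end{equation}
Taking $\phi=1$ and using the Gauss--Bonnet formula gives the well-known bound $\operatorname{Area}(\si)\geq2\pi$. Throughout the paper we put
$$T_1=0.091,\qquad T_2=0.305,\qquad k=1/T_2,\qquad t_2=\operatorname{artanh}T_2 .$$

\subsection{A curvature estimate}

\begin{prop}\label{curv}
We have $\lambda<k$ on $\si$.
\end{prop}

\begin{proof}
Suppose not. Rescale the metric so that $\max\lambda=k$. The ambient curvature becomes $-\epsilon$, with $0<\epsilon\leq1$. In the universal cover of $\si$, consider the geodesic discs $D_r$ centered at a maximum point of $\lambda$, and put
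$$J=\frac{|\partial D_r|}{2\pi}=re^{y},\qquad \alpha=\frac1{2\pi}\int_{D_r}\lambda,\qquad \mu=\frac1{2\pi}\int_{\partial D_r}\lambda^2 .$$
By Gauss--Bonnet, $J''=\epsilon J+\mu$. Since $1+k^2<12$, comparison gives $r\leq J\leq\sinh(\sqrt{12}\,r)/\sqrt{12}$, so $0\leq y\leq2r^2$. In this proof, integrals without limits are taken over $0<r<\infty$.

Stability passes to the universal cover, and the growth of $J$ allows the test function $e^{-2r}$. It gives $2\int\mu e^{-4r}\leq(4+2\epsilon)\int Je^{-4r}$. We also have $\int\mu e^{-br}=(b^2-\epsilon)\int Je^{-br}-1$ for $b\geq4$. Hence $\int Je^{-4r}\leq1/(14-2\epsilon)$, and
\begin{equation}\label{upper}
I:=\int\mu\,(e^{-4r}-e^{-9r})+80\int Je^{-9r}\leq\frac{16-\epsilon}{14-2\epsilon}\leq\frac54 .
\end{equation}

The product of $\lambda$ and the induced metric is the modulus of the holomorphic Hopf differential. So Carleman's isoperimetric inequality (see \cite{BR}) gives $(\int_{\partial D_r}\sqrt\lambda)^2\geq4\pi\int_{D_r}\lambda$. By Cauchy--Schwarz, $\alpha'\geq2\alpha/J$ and $\mu\geq\alpha'^2/J$. As $\alpha\sim kr^2/2$ at $r=0$, we obtain
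$$\mu\geq k^2re^{-X},\qquad X=3y+4\int_0^r\frac{1-e^{-y(t)}}{t}\,dt .$$
Put $p=16.9\,r(e^{-8r}-e^{-13r})$, $\bar p(r)=\int_r^\infty p$, $\beta=\log(16.9/k^2)$ and $\delta=y-r/2$. Taylor's formula for the exponential gives
\begin{gather*}
\mu\,(e^{-4r}-e^{-9r})\geq p\,(1-\beta+4r-X),\\
e^{-y}\geq e^{-r/2}(1-\delta),\qquad e^{y}\geq e^{r/2}(1+\delta)+\delta^2/2 .
\end{gather*}
Substituting these in $I$, we find
\begin{equation}\label{lower}
I\geq I_0+\int\Big(40re^{-9r}\delta^2-\frac{Qe^{-8.5r}}{r}\,\delta\Big),
\end{equation}
where
$$I_0=\frac{80}{8.5^2}+\int p\,(1-\beta+2.5r)-4\int\bar p\,\frac{1-e^{-r/2}}r>1.2274$$
and
$$Q=1.05625+8.45r-(0.4+5.2r)e^{-5r}+50.7r^2(e^{r/2}-e^{-4.5r})-80r^2 .$$
This function satisfies $Q\geq0$ on $[0,\frac14]$, and $|Q|\leq\max\{\frac14,10r^4e^{r/2}\}$ on $[\frac14,\infty)$. On the first interval we use $y\leq2r^2$, so its contribution to \eqref{lower} is at least
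$$\int_0^{1/4}Qe^{-8.5r}\big(\tfrac12-2r\big)\,dr>0.0251 .$$
On the second we minimize over $\delta$, so its contribution is at least
$$-\int_{1/4}^\infty\frac{Q^2e^{-8r}}{160r^3}\,dr\geq-\frac{e^{-2}}{320}-\frac{75}{7^6}>-0.0011 .$$
Thus $I>1.251$, which contradicts \eqref{upper}.
\end{proof}

\begin{lem}\label{far}
Let $x_1\neq x_2$ be points of the universal cover of $\si$, immersed in $\hy$. Suppose that normal segments of length less than $t_2$ join them to the same point $z$. Then their intrinsic distance is greater than $\pi\sinh t_2$.
\end{lem}

\begin{proof}
Let $f=\cosh\operatorname{dist}(z,\cdot)$ along the intrinsic geodesic from $x_1$ to $x_2$, parametrized by arclength on $[0,D]$. By Proposition \ref{curv} and the concavity of $\sqrt{f^2-1}$,
$$f''\geq f-k\sqrt{f^2-1}\geq(k^2-1)(\cosh t_2-f).$$
So $g=\cosh t_2-f$ satisfies $g''+\omega^2g\leq0$, where $\omega=\sqrt{k^2-1}=1/\sinh t_2$. At both ends, $g>0$ and $g'=0$. If $D\leq\pi/\omega$, integration against $\cos\omega(t-D/2)$ gives $\omega\sin(\omega D/2)\,(g(0)+g(D))\leq0$, a contradiction.
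\end{proof}

\subsection{The cut locus}

Suppose now that $\si$ is embedded and bounds a compact domain $H$, and compute $A$ with the inward normal. Let $d$ be the distance to $\si$ in $H$, let $S\subset H$ be the cut locus, and let $c(x)$ be the distance from $x\in\si$ to its cut point. We write $T=\tanh c$ on $\si$ and $T=\tanh d$ on $S$. On $\si$ we put $\rho=\lambda T$, so that $\rho\leq1$. Then
\begin{equation}\label{vol}
\vol(H)=\int_\si v\,dA,\qquad v=\int_0^T\frac{1-\lambda^2t^2}{(1-t^2)^2}\,dt\geq0 .
\end{equation}
Using $(1-t^2)^{-2}\geq1+2t^2$, we get
\begin{equation}\label{vlow}
v\geq T+T^3\big(\tfrac23-\tfrac38\lambda^2\big)\ \text{ if }T\leq T_2,\qquad v>0.0887\ \text{ if }T\geq T_1 .
\end{equation}

From now on we only consider the part of $S$ where $T\leq T_2$. By Proposition \ref{curv} it contains no focal points of minimizing segments. Near each of its points, $d=\min\{d_1,\dots,d_m\}$, where $m\geq2$ is the number of minimizing segments. The $d_i$ are analytic distance functions to pieces of $\si$, with distinct unit gradients $n_i$. In particular this part of $S$ is a compact semianalytic set.

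The points with $m=2$ form smooth surfaces, which we call \emph{pages}. Three distinct unit vectors are never collinear as points, so the equations $d_1=d_2=d_3$ define a regular curve. Hence the points with $m\geq3$ form a finite graph $Y$, and we may assume that $m$ is constant on each open edge. We give the edges the measure $d\tau=(m-2)\,ds$.

On a page, define $\theta\in[0,\pi/2)$ by $|n_1-n_2|=2\cos\theta$. The gradient of $d$ along the page is $(n_1+n_2)/2$, of norm $\sin\theta$. Put $W=\sqrt{1-T^2}\tan\theta$. We also regard $\theta$ and $W$ as functions defined almost everywhere on $\{T\leq T_2\}\subset\si$. The Jacobi equation gives
\begin{equation}\label{jac}
\begin{gathered}
B_i:=\nabla^2d_i|_{n_i^\perp}=(T-A_i)(1-TA_i)^{-1}=\frac{T(1-\lambda_i^2)-(1-T^2)A_i}{1-\rho_i^2},\\
d\sigma:=(1-T^2)\cos\theta\,dA_S=(1-\rho_i^2)\,dA_i .
\end{gathered}
\end{equation}
Here the index $i=1,2$ refers to the foot of the $i$-th segment, and $dA_i$ is the area element of $\si$ there.

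\begin{lem}\label{flux}
For every Lipschitz function $\eta=\eta(T)\geq0$ which vanishes for $T\geq T_2$,
$$\int_\si\eta T(1-\lambda^2)\geq\int_\si\Big(\eta T\lambda^2-\frac{\eta'}2(1-\rho^2)\Big)W^2+\sqrt3\int_Y\eta\,(1-T^2)\,d\tau .$$
\end{lem}

\begin{proof}
On the pages consider the bounded tangent field $E=(n_1+n_2)/|n_1-n_2|$. Let $\nu=(n_1-n_2)/|n_1-n_2|$ and $b=(\nabla^2d_1+\nabla^2d_2)(\nu,\nu)$. Then $\dv_S(n_1+n_2)=\tr B_1+\tr B_2-b$. Since $\nabla^2d_i(n_i,\cdot)=0$, the derivative of $\log|n_1-n_2|$ in the direction $n_1+n_2$ is $-b$. Therefore
$$\dv_SE=\frac{\tr B_1+\tr B_2}{2\cos\theta}.$$
With \eqref{jac} and $\langle E,\nabla_S d\rangle=\sin^2\theta/\cos\theta$, this gives
\begin{align*}
\dv_S\big((1-T^2)E\big)\,dA_S&=\sum_{i=1,2}T\big(1-\lambda_i^2-\lambda_i^2W^2\big)\,dA_i,\\
\big\langle(1-T^2)E,\nabla_S T\big\rangle\,dA_S&=\frac12\sum_{i=1,2}(1-\rho_i^2)W^2\,dA_i .
\end{align*}
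We apply the divergence theorem to $\eta(1-T^2)E$. The vertices do not contribute because the field is bounded.

Along an edge, the projections of $n_1,\dots,n_m$ to the normal plane have equal length. They divide that plane into angles $2\varphi_1,\dots,2\varphi_m$, with $\sum\varphi_j=\pi$. There is one page for each angle, and its outward conormal is the bisector of the angle. So the flux of $E$ into the edge is $\sum\cot\varphi_j$ per unit length. The cotangents of the angles of a triangle add up to at least $\sqrt3$, that is, $\cot\varphi+\cot\varphi'\geq\cot(\varphi+\varphi')+\sqrt3$ when $\varphi+\varphi'<\pi$. Merging angles until only two remain, we obtain $\sum\cot\varphi_j\geq(m-2)\sqrt3$.
\end{proof}

\subsection{Turning of a normal field}

\begin{lem}\label{twist}
Let $z(t)$, $0\leq t\leq1$, be a piecewise smooth path in $\hy$, and let $n(t)$ be a continuous, piecewise smooth unit field along it with $n\perp z'$. Put $L=\int|z'|$ and $R=\int|Dn/dt|$. If $\gamma\in\operatorname{PSL}_2(\mathbb C)$ takes $(z(0),n(0))$ to $(z(1),n(1))$, then
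$$|\im\tr\gamma|\leq2\sinh\frac L2\,\sin\frac{\min\{R,\pi\}}2 .$$
\end{lem}

\begin{proof}
After conjugation, $z(0)$ is the fixed point of $\operatorname{SU}(2)$ and $n(0)$ is tangent to the axis of the diagonal subgroup. Write $(z(t),n(t))=g(t)(z(0),n(0))$, with $g(t)\in\operatorname{SL}_2(\mathbb C)$ and $g(0)=1$. Since $n\perp z'$, we can choose $g$ so that
$$g^{-1}g'=\frac12\begin{pmatrix}0&\zeta+\omega\\ \bar\zeta-\bar\omega&0\end{pmatrix},\qquad|\zeta|=|z'|,\quad|\omega|=|Dn/dt| .$$
Define $a,b,e,f$ by $g_{11}=a+e$, $\bar g_{22}=a-e$, $g_{12}=b+f$ and $\bar g_{21}=b-f$. Then
$$2e'=f\bar\zeta-b\bar\omega,\qquad2f'=e\zeta+a\omega .$$
Let $L(t)$ and $R(t)$ be the two integrals up to time $t$. From $\det g=1$ and $\sum|g_{ij}|^2=2\cosh\operatorname{dist}(z(0),z(t))$ we get
$$|a|^2+|f|^2\leq\cosh^2(L(t)/2),\qquad|b|^2+|e|^2\leq\sinh^2(L(t)/2).$$
We claim that, as long as $R(t)\leq\pi$,
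$$|e|\leq\sinh\frac{L(t)}2\sin\frac{R(t)}2,\qquad|f|\leq\cosh\frac{L(t)}2\sin\frac{R(t)}2 .$$
By the Lie product formula, it suffices to treat paths made of intervals on which $\omega=0$ or $\zeta=0$. If $\omega=0$, the bounds are preserved because $2|e|'\leq|f|L'$ and $2|f|'\leq|e|L'$. If $\zeta=0$, they are preserved because
$$2|e|'\leq R'\sqrt{\sinh^2(L/2)-|e|^2},\qquad2|f|'\leq R'\sqrt{\cosh^2(L/2)-|f|^2}.$$
This proves the claim. Finally, $\gamma=\pm g(1)\operatorname{diag}(\chi,\bar\chi)$ with $|\chi|=1$, so $|\im\tr\gamma|\leq2|e(1)|$.
\end{proof}

\subsection{Main example}\label{example}

We use the following facts about the Weeks manifold $\hy/\Gamma$; see \cite{CFJR} and \cite{MR}. Its volume is $0.94270\ldots$, and its first homology is $\z/5\oplus\z/5$. It is arithmetic. Its invariant trace field is $\mathbb Q(\xi)$, where $\xi^3-\xi+1=0$, and the ring of integers is $\z[\xi]$. Its invariant quaternion algebra is ramified at the real place and at the prime $\mathfrak p=(5,\xi-3)$.

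\begin{prop}\label{spec}
The Weeks manifold satisfies the hypotheses of Theorem \ref{volume}.
\end{prop}

\begin{proof}
As $H_1$ has odd order, $\Gamma$ is generated by squares. So it lies in the group of elements of norm one of a maximal order, modulo $\pm1$. Reduction at the ramified prime $\mathfrak p$ maps $\Gamma$ to the group of elements of norm one of $\mathbb F_{25}$, modulo $\pm1$. This group is $\z/3$, so the map is trivial. Thus the trace $t=a+b\xi+c\xi^2$ of a nontrivial element, where $a,b,c\in\z$, satisfies
$$a+3b+9c\equiv\pm2\pmod5 .$$
By ramification at the real place, its real conjugate $t'$ satisfies $|t'|<2$.

Recall that $4\cosh(\ell/2)=|t-2|+|t+2|$. If $|\rea t|>3.53$, then $\ell>2.33$. If $|\im t|\geq0.6$, then $2\sinh(\ell/2)\geq0.6$, so $\ell>0.59$. Suppose that neither holds. We have $\xi\approx0.66236+0.56228i$, with real conjugate $-1.32472$, so
\begin{align*}
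|\rea t-t'|&\approx|1.9871b-1.6323c|<5.53,\\
|\im t|&\approx|0.5623b+0.7449c|<0.6 .
\end{align*}
Up to sign, this leaves $(b,c)=(0,0)$, $(1,0)$ or $(1,-1)$. The bounds on $t'$ and $\rea t$ then give, respectively, $|a|\leq1$, $0\leq a\leq3$ and $a=2$. Only $t=\xi$ satisfies the congruence. For this trace, $\im t>0.5622$ and $\ell=0.5846\ldots$
\end{proof}

Since $2\cdot0.4714>0.94271$, Theorem \ref{weeks} follows from Theorem \ref{volume} and Proposition \ref{spec}.

\section{The counterexample}\label{main}

Let $M$ and $\si$ be as in Theorem \ref{volume}. Since $H_2(M;\z/2)=0$, the surface $\si$ separates $M$ into two domains. We suppose that one of them, $H$, satisfies
\begin{equation}\label{small}
\vol(H)\leq0.4714,
\end{equation}
and derive a contradiction. Let $\tau(T)$ be the $\tau$-measure of the part of $Y$ below the level $T$. In Lemma \ref{flux}, let $\eta$ increase to the indicator function of $[0,T_2)$ through nonincreasing functions. Since $T(1-\lambda^2)\leq v$ for $T\leq T_2$, we get, for $T<T_2$,
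\begin{equation}\label{tau}
\tau(T)\leq\frac{0.4714}{\sqrt3\,(1-T_2^2)}<0.301 .
\end{equation}

\subsection{Level curves}

Fix a level $T\in(T_1,T_2)$ which is a regular value on the pages and on the edges, and which contains no vertex of $Y$. Almost every level has these properties. The level set $G\subset S$ is a finite graph, possibly with circle components. Its vertices are the points of $G\cap Y$, and they have valence $m$. We call the level \emph{singular} if $G$ has a vertex. The sum of the valences is even, so on a singular level
\begin{equation}\label{parity}
\sum_{G\cap Y}(m-2)\geq2 .
\end{equation}

Consider the pairs $(z,n_i)$ with $z\in G$. Each arc of $G$ has two such lifts, and at a vertex each $n_i$ belongs to exactly two arcs. So the pairs form closed curves, which we call \emph{loops}; their feet form the boundary of the corresponding superlevel set in $\si$. We orient them as this boundary. The two lifts of an arc then have the opposite directions $\pm\,n_1\times n_2$. Along a loop, $n_i\perp z'$ and $Dn_i/dt=B_iz'$. Put
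$$L=L(T)=\operatorname{Length}(G),\qquad R=R(T)=\frac12\int_G\big(|B_1z'|+|B_2z'|\big)\,ds ,$$
where $z'$ is the unit tangent. Thus the loops have total length $2L$ and total turning $2R$.

Let $G^+$ be the union of $G$ with the part of $Y$ below the level $T$. Its length is at most $L+\tau$, where $\tau=\tau(T)$.

\begin{lem}\label{essential}
If $L+\tau<2.33$, then $G^+$ contains a closed curve which is homotopically nontrivial in $M$.
\end{lem}

\begin{proof}
Suppose not. The part $Z$ of $S$ below the level $T$ is a $2$-chain modulo $2$ with boundary in $G^+$. Decompose $\partial Z$ into simple closed curves without common edges.

We first show that each of these curves is null-homotopic in $H$. Multiply lengths in $H$ by
$$\psi=\frac{T_2+T_1}{T_2+\min\{d,T_1\}} .$$
The outward derivative of $\log\psi$ at $\si$ is $k$, so the boundary becomes strictly convex, by Proposition \ref{curv}. We have $\psi=1$ on $G$ and $\psi<1.3$ everywhere. By \eqref{tau}, the new length of our curve is less than $2.43$. We smooth $1/\psi$ in the interior, changing its values and its Lipschitz constant arbitrarily little.

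If the curve were nontrivial in $H$, it would be freely homotopic to a closed geodesic of the new metric, of length less than $2.43$. This geodesic lifts to a closed curve in $\hy$, whose hyperbolic curvature is at most $|\nabla\log\psi|=\psi|\nabla(1/\psi)|$. Closed curves in $\hy$ have total curvature at least $2\pi$ \cite{Sz}. So its new length is at least $2\pi/\sup|\nabla(1/\psi)|>2.48$, a contradiction.

A $C^2$-small conformal change of the hyperbolic metric makes $H$ strictly mean convex and keeps the curvature negative. In such a domain, a null-homotopic Jordan curve bounds a least area disc, by the work of Morrey and Meeks--Yau (see \cite{MY}). The disc has nonpositive curvature, so its area is at most the square of its boundary length divided by $4\pi$ \cite{BR}. Hence $\partial Z$ is filled by discs in $H$ of total hyperbolic area less than $0.433$. Together with $Z$, they form a cycle modulo $2$.

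Let $z$ be a point of a page below the level $T_1$. The two minimizing segments at $z$ form an arc which crosses $Z$ exactly once. Close this arc by a path in $M\setminus H$. Since $H_2(M;\z/2)=0$, the arc must meet one of the discs. At distance $t\leq c$ from the $i$-th foot, the parallel surface has area element $(\cosh^2t-\lambda_i^2\sinh^2t)\,dA_i\geq d\sigma$. Projecting the discs along the segments, we see that these points $z$ have $\sigma$-measure at most $0.433$. By \eqref{jac},
$$\operatorname{Area}\big(\{T<T_1\}\subset\si\big)\leq\frac{2\cdot0.433}{1-k^2T_1^2}<0.951 .$$
Now \eqref{vlow} gives $\vol(H)>0.0887\,(2\pi-0.951)>0.472$, contrary to \eqref{small}.
\end{proof}

In the quadrant $L,R\geq0$, consider the convex set
$$\mathcal R=\Big\{(L,R):\ \sinh\frac L2\,\sin\frac{\min\{R,\pi\}}2\geq0.2811\Big\},$$
and let $\mathcal C$ be the convex hull of $\mathcal R\cup\{L\geq2.33\}$. Both sets are preserved by increasing either coordinate.

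\begin{prop}\label{levels}
Either $(L+\tau,R)\in\mathcal C$, or the level is singular and $L+\tau\geq0.85$.
\end{prop}

\begin{proof}
We may assume $L+\tau<2.33$. By Lemma \ref{twist} and \eqref{hyp}, the length and turning of a loop which is nontrivial in $M$ give a point of $\mathcal C$. If there are two such loops, then $(L,R)\in\mathcal C$ and we are done. So assume there is at most one.

Put $\ell_0=0.584$. By Lemma \ref{essential}, some component $G_0$ of $G^+$ has nontrivial image in $\pi_1(M)$. Its length is at least $\ell_0$, so by \eqref{tau} it is not contained in $Y$. If the level were not singular, $G_0$ would be a circle of $G$, and its lifts would be two nontrivial loops. Hence the level is singular, and we may assume $L+\tau<0.85$.

The image of $\pi_1(G_0)$ is cyclic. Otherwise, two of the generators determined by a spanning tree would not commute in $\Gamma$. They span a subgraph which either has two nontrivial cycles without common edges, or is a theta graph with three nontrivial cycles. Its length would be at least $3\ell_0/2>0.85$.

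Let $\gamma$ generate the image. Projection to the axis of $\gamma$ gives a $1$-Lipschitz surjection $h\colon G_0\to\re/\ell(\gamma)\z$. A closed curve in $G_0$ is trivial in $M$ exactly when $h$ has degree zero on it. Let $K$ be the set of values whose preimage is a single point, interior to an arc of $G$, at which $h'\neq0$. Almost every other value has two preimages in $G$ or one in $Y$. Therefore
\begin{equation}\label{count}
L+2\tau\geq2\ell_0-|K| .
\end{equation}
In particular $|K|>0$, by \eqref{tau}.

If the two lifts of a point of $h^{-1}(K)$ belonged to different loops, both loops would have degree $\pm1$. So they belong to the same loop, which crosses the point twice, in opposite directions. The point cuts this loop into two closed paths of degree zero. Lift the loop to a closed curve in $\hy$, on which $h$ becomes a real function. One of the two paths lies above the point, and the other lies below it.

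Take a nonempty compact set $K'\subset K$ and a loop meeting $h^{-1}(K')$. On its lift, consider the path above the highest point of $h^{-1}(K')$ and the path below the lowest one. Their interiors are disjoint and avoid $h^{-1}(K')$. If $L'$ and $R'$ are their average length and turning, then
$$L\geq|K'|+L',\qquad R\geq R' .$$
Each of the two paths joins two different normals at one point of $\hy$. By Lemma \ref{far}, its feet describe a path of length at least $\pi\sinh t_2$. In the hyperboloid model the foot of $(z,n)$ is $z\cosh c-n\sinh c$. So $L'\cosh c+R'\sinh c\geq\pi\sinh t_2$, and since $c<t_2$, we get $R'\geq\pi-kL'$. Letting $|K'|\to|K|$ and using \eqref{count}, we conclude that
$$R\geq\pi-2k(L+\tau-\ell_0),\qquad\ell_0\leq L+\tau<0.85 .$$
Thus $(L+\tau,R)$ lies on or above the segment from $(0.584,\pi)$ to $(0.85,1.397)$. Both ends of this segment belong to $\mathcal R$, so $(L+\tau,R)\in\mathcal R$.
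\end{proof}

\subsection{Choice of weights}

From now on we take
$$\eta(T)=4.65\,\big(T_2-\max\{T,T_1\}\big)\qquad(0\leq T\leq T_2),$$
extended by zero. For $0\leq\lambda\leq k$, put $\rho=\lambda T$ and
\begin{align*}
P&=1-\eta+\eta\lambda^2+T^2\big(\tfrac23-\tfrac38\lambda^2\big),&N&=1+(2T_2T-3T^2)\lambda^2,\\
q&=(1-T^2)\lambda+T|\lambda^2-1|,&s&=\sqrt{37.2\,T(1-T^2)} .
\end{align*}
Write $P_0(T)=P(T,0)$. We have $N\geq1-\rho^2\geq0$ and $P\geq(1-\rho^2)P_0\geq0$. We call a pair of nonnegative numbers $(u,w)$ \emph{admissible} at $T$ if
\begin{equation}\label{adm}
F:=u(1-\rho^2)+wq\leq\sqrt{NP}\qquad\text{for all }\lambda\in[0,k].
\end{equation}
So $(\sqrt{P_0},0)$ is admissible, and every admissible pair has $u\leq\sqrt{P_0}$.

\begin{lem}\label{weights}
On $[0.091,0.304]$ there are continuous functions $u,w,V$ such that $(u,w)$ is admissible, $uL+wR\geq V$ for all $(L,R)\in\mathcal C$, and
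$$\int_{0.091}^{0.304}\min\{sV,\,2.73\}\,dT>0.473 .$$
\end{lem}

\begin{proof}
We interpolate linearly the values of $u$, $w$ and $V$ in the following table. Its last column is a lower bound for $\min\{sV,2.73\}$.
\begin{center}
\begin{tabular}{ccccc}
\hline
$T$&$u$&$w$&$V$&$\min\{sV,2.73\}$\\
\hline
0.091&0.088&0.110&0.205&0.37\\
0.105&0.233&0.290&0.542&1.06\\
0.125&0.325&0.404&0.757&1.61\\
0.145&0.378&0.470&0.880&2.02\\
0.165&0.422&0.500&0.962&2.35\\
0.185&0.488&0.467&1.010&2.60\\
0.205&0.583&0.384&1.019&2.73\\
0.225&0.675&0.304&0.997&2.73\\
0.245&0.765&0.228&0.947&2.73\\
0.265&0.852&0.156&0.870&2.63\\
0.285&0.937&0.087&0.764&2.38\\
0.304&1.021&0.013&0.606&1.94\\
\hline
\end{tabular}
\end{center}

\emph{Admissibility.} Each row satisfies the stronger inequality
\begin{equation}\label{node}
F+10^{-3}(1+\lambda^2)\leq\sqrt{N\,(P-10^{-4})}\qquad(0\leq\lambda\leq k).
\end{equation}
After squaring, this says that an explicit quartic polynomial in $\lambda$ is nonnegative on $[0,1]$, and another one on $[1,k]$, which is checked directly.

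Now fix $\lambda$, and let $T$ vary between two consecutive rows, which are at most $0.02$ apart. The function $N$ is concave in $T$, and $\partial_T^2P\leq4/3$. So $N$ and $P$ dominate the linear interpolants of $N$ and $P-10^{-4}$. The geometric mean is concave, so $\sqrt{NP}$ dominates the linear interpolant of the right side of \eqref{node}.

On the other hand, the table gives $u\leq1.03$, $w\leq0.5$, $Tu'\leq1.4$, $Tw'\leq1.4$ and $w'\geq-4.2$. Hence
$$-\partial_T^2F=(2u+4Tu')\lambda^2+(2w+4Tw')\lambda-2w'|\lambda^2-1|\leq20(1+\lambda^2).$$
So $F$ exceeds its linear interpolant by at most $10^{-3}(1+\lambda^2)$. This proves \eqref{adm}.

\emph{The bound on $\mathcal C$.} By linearity it suffices to consider the rows. In each of them, $V\leq2.33u$. The minimum of $uL+wR$ over $\mathcal R$ is attained at the boundary point where $u\tanh(L/2)=w\tan(R/2)$. At this point, $y=\sinh^2(L/2)$ is the positive root of
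$$u^2y^2=0.2811^2\big((u^2+w^2)y+w^2\big).$$
Substitution shows that the minimum is at least $V$ in each row.

\emph{The integral.} The trapezoidal sum of the last column is $0.47345$. The function $s$ is concave, so we may replace it by its linear interpolant. At the fraction $t$ of an interval, the product of the interpolants of $s$ and $V$ equals the interpolant of $sV$ minus $t(1-t)\Delta s\,\Delta V$, where $\Delta$ denotes the increment over the interval. Hence the integral falls short of the trapezoidal sum by at most $\frac16\sum\Delta T\max\{\Delta s\,\Delta V,0\}<0.0004$.
\end{proof}

We need one more inequality, for the singular levels. Write $x=T_2-\max\{T,T_1\}$, and put
$$\bar u=s\sqrt{P_0},\qquad U=3.31x-6.1x^2,\qquad\kappa=\sqrt3\,\eta\,(1-T^2)-U .$$
Clearly $\kappa\geq0$ on $[0,T_2]$. On $[T_1,T_2]$ these explicit functions satisfy
\begin{equation}\label{sing}
\bar u\leq3.31-12.2x,\qquad0.85\,\bar u+\frac{2\kappa}{1-T^2}\geq2.73 .
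\end{equation}
(The last expression is about $2.741$ at $T_1$, and its interior local minimum, near $T=0.24$, is about $2.76$.) The first inequality implies $U(T)\geq\int_{\max\{T,T_1\}}^{T_2}\bar u$.

\begin{proof}[Proof of Theorem \ref{volume}]
For almost every $T\in[0.091,0.304]$ we choose an admissible pair $(u_*,w_*)$ as follows. If $(L+\tau,R)\in\mathcal C$, we take the pair $(u,w)$ of Lemma \ref{weights}. Otherwise we take $(\sqrt{P_0},0)$. In this case the level is singular and $L+\tau\geq0.85$, by Proposition \ref{levels}.

By \eqref{vol} and Lemma \ref{flux},
\begin{equation}\label{total}
\vol(H)\geq\int_\si\Phi\,dA+\int_Y(U+\kappa)\,d\tau,
\end{equation}
where
$$\Phi=v-\eta T(1-\lambda^2)+\Big(\eta T\lambda^2-\frac{\eta'}2(1-\rho^2)\Big)W^2 .$$
By \eqref{vlow}, $\Phi\geq TP$ where $T<T_2$, so $\Phi\geq0$ everywhere. Where $0.091<T<0.304$, we have
$$\Phi\geq TP+\frac{4.65}2NW^2\geq\frac s2\tan\theta\,\sqrt{NP}\geq\frac s2\tan\theta\,\big(u_*(1-\rho^2)+w_*q\big).$$
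By \eqref{jac}, the operator norm of $B_i$ is at most $q/(1-\rho^2)$, evaluated at the $i$-th foot. Moreover $|\nabla_ST|\,dA_S=\tan\theta\,d\sigma$. Adding the contributions of the two feet and using the coarea formula on the pages, we obtain
$$\int_\si\Phi\,dA\geq\int_{0.091}^{0.304}s\,(u_*L+w_*R)\,dT .$$

By Fubini's theorem and $su_*\leq\bar u$,
$$\int_YU\,d\tau\geq\int_{0.091}^{0.304}su_*\,\tau(T)\,dT .$$
Along an edge, the derivative of $T$ with respect to arclength is at most $1-T^2$ in absolute value. So, by \eqref{parity}, $\int_Y\kappa\,d\tau$ is at least the integral of $2\kappa/(1-T^2)$ over the singular levels.

We insert these three bounds in \eqref{total}. A level with $(L+\tau,R)\in\mathcal C$ contributes at least $s\,(u(L+\tau)+wR)\geq sV$. Any other level contributes at least $0.85\,\bar u+2\kappa/(1-T^2)\geq2.73$, by \eqref{sing}. Lemma \ref{weights} now gives $\vol(H)>0.473$, which contradicts \eqref{small}.
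\end{proof}

\section{Further discussion}\label{last}

Theorem \ref{weeks} completes the list of geometries in which the phenomenon found by Lima occurs.

\begin{cor}
A Thurston geometry has a closed quotient containing no closed embedded minimal surface with stable two-sided covering if, and only if, it is $\mathbb S^3$, $\nil$, $\psl(\re)$ or $\hy$.
\end{cor}

\begin{proof}
Examples are given by the round sphere, by \cite[Theorem 1]{L} and by Theorem \ref{weeks}. A closed manifold modelled on one of the other four geometries is non-orientable, reducible or Haken. By \cite[Section 4]{L}, it contains such a surface for every metric.
\end{proof}

Marques and Neves \cite[Section 3]{MN} consider closed orientable $3$-manifolds with no embedded non-orientable surfaces and no embedded stable minimal surfaces. They show that these have the two properties below, which are classical under positive Ricci curvature. By Theorem \ref{weeks}, their results apply to a manifold of constant negative curvature.

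\begin{cor}
In the Weeks manifold, every connected closed embedded minimal surface is a Heegaard surface, and any two such surfaces intersect.
\end{cor}

Our proof uses nearly all the room allowed by the volume of the Weeks manifold. It does not produce an infinite family of hyperbolic examples, and it does not determine which non-Haken manifolds carry a metric without embedded stable minimal surfaces.\\

\noindent
{\bf Question}: Are there infinitely many closed hyperbolic $3$-manifolds which, with the hyperbolic metric, contain no closed embedded minimal surface whose two-sided covering is stable?

\end{document}
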